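\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Cam}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Splitting primitive coherent configurations}
\author{Claude}
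\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every primitive coherent configuration of degree $n$ has Weisfeiler--Leman dimension $n^{o(1)}$. The previous bound, due to Sun and Wilmes, was $n^{1/3+o(1)}$.

More precisely, unless the configuration is a Cameron sandwich in the sense of Eberhard, it is completely split by individualizing $n^{o(1)}$ vertices and running the Weisfeiler--Leman algorithm in dimension $n^{o(1)}$. There is no hypothesis on the rank or the automorphism group, and the proof uses no group theory.
\end{abstract}

\maketitle

\section{Introduction}

A coherent configuration can be symmetric in two senses. It may have many automorphisms, or it may only seem to, in that no counting argument of moderate size tells its vertices apart. The second kind of symmetry is the one seen by the Weisfeiler--Leman (WL) algorithm, and it is the one that obstructs combinatorial isomorphism tests. It can be present when there are no nontrivial automorphisms at all.

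Babai's programme predicts that a \emph{primitive} configuration is very symmetric only if it is built from Johnson schemes. In this paper we prove that prediction for the second kind of symmetry, down to every power of the degree.

\subsection{Definitions}

A \emph{homogeneous coherent configuration} $\X$ on a set $V$ of size $n$ (the \emph{degree}) is a partition of $V^2$ into \emph{colors} with three properties. The diagonal is a color. The transpose $a^*$ of a color $a$ is a color. Finally, writing $\chi(u,v)$ for the color of $(u,v)$, the number of $w$ with given values of $\chi(u,w)$ and $\chi(w,v)$ depends only on $\chi(u,v)$. Thus the adjacency matrices of the colors span an algebra.

The \emph{rank} of $\X$ is the number of colors. For a union of colors $M$ we write $M(u)=\{v:(u,v)\in M\}$, and we call $n_M=|M(u)|$ its \emph{valency}. We say $\X$ is \emph{primitive}, or a PCC, if every nondiagonal color is a connected digraph. Such a digraph is regular, and hence strongly connected.

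Write $\X\le\X'$ if $\X$ refines $\X'$. The tensor power $\J(m,k)^d$ of the Johnson scheme has as vertices the $d$-tuples of $k$-subsets of an $m$-set, and the color of $(u,v)$ is the vector $(|u_i\sm v_i|)_i$. Forgetting the order of the entries gives the full Cameron scheme $\Cam(m,k,d)$. Following Eberhard~\cite{E}, we call $\X$ a \emph{Cameron sandwich} if
\[
\J(m,k)^d\le\X\le\Cam(m,k,d)
\]
for some $m,k,d$. This includes the configurations of rank $2$.

Two tuples of vertices, of the same length at most $K$, are \emph{$K$-equivalent} if they satisfy the same formulas of first-order logic with counting quantifiers and $K$ variables. Here the language has a binary symbol for each color. This logic has the same strength as the $(K-1)$-dimensional WL algorithm~\cite{CFI}. The \emph{WL dimension} of $\X$ is the least $K$ such that every structure satisfying the same $(K+1)$-variable sentences as $\X$ is isomorphic to $\X$.

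We call $\X$ \emph{$K$-split} if there is a tuple $p$ of at most $K-2$ vertices such that the tuples $(p,v)$, for $v\in V$, are pairwise $K$-inequivalent. In this case the WL dimension is less than $K$. Indeed, any structure with the same $K$-variable theory contains a tuple $p'$ satisfying the same formulas as $p$, and matching each $(p,v)$ with its equivalent $(p',v')$ gives an isomorphism.

\subsection{The theorems of Babai and Sun--Wilmes}

General graphs can have linear WL dimension~\cite{CFI}. Even vertex-transitive graphs can have WL dimension $\Omega(\sqrt n)$~\cite{FKPV}. The first bound for PCCs is due to Babai~\cite{B81}, who showed that every PCC of rank at least $3$ is $O(\sqrt n\log n)$-split. It was improved more than thirty years later~\cite{SW}.

\begin{theorem}[Sun--Wilmes]
Every PCC of degree $n$ and rank at least $3$, other than $\J(m,2)$ and $\Cam(m,1,2)$, is completely split by color refinement after individualizing $n^{1/3}(\log n)^{O(1)}$ vertices.
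\end{theorem}

Below the exponent $1/3$ there are further exceptions. By analogy with Cameron's theorem on large primitive groups~\cite{C}, Babai conjectured that the PCCs with many automorphisms are all orbital configurations of Cameron's groups. Eberhard~\cite{E} found counterexamples at the exponent $1/8$. He proposed that the correct list of exceptions is the list of Cameron sandwiches.

The case of rank $3$ is now understood. Dbouk, Germany, Mouawad and Najem~\cite{DGMN}, and independently Novotn\'y~\cite{N}, proved that strongly regular graphs have WL dimension $O(\log n)$. This is sharp even for graphs with trivial automorphism group~\cite{DGMN}. Both proofs depend on inequalities between the parameters of a strongly regular graph.

\subsection{Splitting}

We treat all ranks and all exponents.

\begin{theorem}\label{thm:main}
Let $\eps>0$, and let $\X$ be a PCC of degree $n\ge n_0(\eps)$. Then either
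\begin{enumerate}
\item $\X$ is a Cameron sandwich or
\item $\X$ is $\lfloor n^\eps\rfloor$-split.
\end{enumerate}
In both cases the WL dimension of $\X$ is at most $n^\eps$.
\end{theorem}

The rigid examples just mentioned show that the order of $\Aut(\X)$ does not control splitting. There is an implication in the other direction: the tuple $p$ is a base for $\Aut(\X)$, so case (2) gives $|\Aut(\X)|\le\exp(n^\eps\log n)$. This is enough to remove the conjectural hypothesis from \cite[Proposition~1.8]{E}.

The theorem stops short of a polylogarithmic bound, which is what the analogy with \cite[Conjecture~1.7]{E} suggests, and the proof gives no explicit $n_0$. Unlike Sun and Wilmes, we also need the WL algorithm in high dimension rather than color refinement.

Here is an outline. In Section~\ref{sec:dominant} we reduce to the case in which one color covers almost all pairs, so that the other colors form a sparse graph. If a difference of two neighborhoods in this graph is nearly a clique, then the vertices are sets of bounded size, and Section~\ref{sec:linear} finds the sandwich. Otherwise we maintain a set $Z$ of ``coordinates'', a few of which suffice to determine any vertex, and we shrink $Z$ until all of it can be individualized.

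The main step is Proposition~\ref{prop:transfer}. If $Z$ is partitioned invariantly into blocks, then the names of the blocks and the contents of a few of them again form a set of coordinates. Its source is Lemma~\ref{lem:biclique}, an inequality for complete bipartite graphs in the color with the most common neighbors.

Several ingredients have earlier models. Random resolving sets come from \cite{B81}, and the use of a dominant color and of large cliques from \cite{SW}. Expansion by random geodesics is a standard argument; compare \cite{PS}. The passage to quotients and neighborhoods in Section~\ref{sec:descent} is modelled on Babai's Split-or-Johnson routine~\cite{B16}. Passing information along random individualized vertices is also the mechanism of \cite{DGMN,N}. The language of Section~\ref{sec:types} is borrowed from model theory.

\section{The dominant color}\label{sec:dominant}

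Let $\X$ be a PCC. A vertex $x$ \emph{distinguishes} $u$ and $v$ if $\chi(x,u)\ne\chi(x,v)$. Let $D(u,v)$ be the proportion of such $x$. This is a metric, and it depends only on $\chi(u,v)$.

A set is \emph{resolving} if every two distinct vertices are distinguished by one of its elements. If $D(u,v)\ge\eta$ for all $u\ne v$, then by the union bound there is a resolving set of size $O(\eta^{-1}\log n)$. We therefore study small values of $D$.

\begin{lemma}\label{lem:diameter}
Let $\gamma>0$ and let $n$ be large. If $S$ is a nondiagonal color with $D(S)\le n^{-\gamma}$, then the graph $S\cup S^*$ has diameter $O_\gamma(1)$.
\end{lemma}

\begin{proof}
Fix an integer $j>2/\gamma$ and let $r=2^jn^{-\gamma}$. Call a color $a$ \emph{low} if there are $x,w,w'$ with $\chi(x,w)=a$ and $D(w,w')\le r$ such that $a'=\chi(x,w')$ satisfies $a'\ne a$ and $n_{a'}\ge n_a$. For each low color $a$ fix such an $a'$ and the corresponding color $b=\chi(w,w')$. Let $\beta n$ be the total valency of the low colors.

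We claim that $\beta\le n^{-\gamma/2}$. Fix $u$ and let $B_i=\{w:D(u,w)\le ir\}$. There are at least $|B_i|(\beta-ir)n$ pairs $(w,x)$ such that $w\in B_i$ and $\chi(x,w)=\chi(x,u)$ is a low color $a$. Let each such pair divide a unit weight equally among the pairs $(w',x)$ with $\chi(w,w')=b$ and $\chi(x,w')=a'$.

If there are $p$ of these, then by coherence each of them receives weight from at most $pn_a/n_{a'}\le p$ pairs. So its total weight is at most $1$. Moreover $w'\in B_{i+1}$, and $x$ distinguishes $u$ and $w'$. Hence
\[
|B_i|(\beta-ir)\le|B_{i+1}|(i+1)r.
\]
If $\beta>n^{-\gamma/2}$, the balls grow by a factor of at least $n^{\gamma/3}$ at each of the first $\lfloor3/\gamma\rfloor+1$ steps. This is impossible, and the claim follows.

Now suppose the diameter exceeds $2^{j+1}$. Then at least half of the vertices are at graph distance more than $2^j$ from any given vertex. Fix $u_0$, and choose $x_1,\dots,x_j$ independently and uniformly. Given $u_{i-1}$, with probability at least $1/3$ the color $\chi(x_i,u_{i-1})$ is not low and the distance from $u_{i-1}$ to $x_i$ exceeds $2^j$. In that case obtain $u_i$ by walking $2^{j-i}$ steps towards $x_i$.

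Suppose all $j$ attempts succeed. The walk from $u_i$ to $u_j$ has length $2^{j-i}-1$, so $u_j$ is strictly closer to $x_i$ than $u_{i-1}$ is. Hence $\chi(x_i,u_j)\ne\chi(x_i,u_{i-1})$. Since $D(u_{i-1},u_j)\le r$, one of these two colors is low, and it must be $\chi(x_i,u_j)$. The probability that some vertex has a low color to every $x_i$ is at most $n\beta^j$. Thus $3^{-j}\le n^{1-j\gamma/2}$, a contradiction.
\end{proof}

Call $\X$ \emph{$\gamma$-sparse} if it has rank at least $3$ and $D(S)\le n^{-\gamma}$ for some nondiagonal color $S$. By the lemma, $D(u,v)=O(D(S))$ for all $u,v$. The average of $D$ is $1-\sum_a(n_a/n)^2$, so some color has valency $(1-O(D(S)))n$. This color is symmetric, and we call it \emph{dominant}.

Let $N$ be the union of all the other colors, including the diagonal. We call $u$ and $v$ \emph{adjacent}, or \emph{neighbors}, and write $u\sim v$, if $(u,v)\in N$. Put
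\[
\nu=n_N,\qquad\rho=\nu/n,\qquad A(u,v)=N(v)\sm N(u).
\]
For a set $U$ we write $N(U)=\bigcup_{u\in U}N(u)$. The letter $c$ denotes positive constants, which may change from line to line.

\begin{lemma}\label{lem:basic}
Let $\X$ be $\gamma$-sparse with $n$ large. Let $R$ be the union of a nondiagonal color and its transpose. The following hold, with constants depending only on $\gamma$.
\begin{enumerate}
\item $\rho=O(\min_{u\ne v}D(u,v))$, the diameter of $R$ is $O(1)$, and $\nu\ge n^c$.
\item Nonadjacent vertices are joined by at most $2\rho\nu^{j-1}$ walks of length $j$ in $N$.
\item If $M\subseteq N$ is a union of colors and $u\ne v$, then $|M(v)\sm M(u)|\ge c(n_M-2\rho\nu)$. In particular $|A(u,v)|\ge c\nu$.
\item Fix $u$, choose $v\in R(u)$ uniformly, and choose $y\in A(u,v)$ uniformly. Then $y$ is uniform in $V\sm N(u)$. Consequently $n_R\ge(n-\nu)/\nu$, and $\Pr_v(v\sim z)\le2\rho$ for each $z\not\sim u$.
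\item Every $f:V\to\mathbf R$ satisfies
\[
\E_{(u,v)\in R}(f(u)-f(v))^2\ge c\,\E_{u,v\in V}(f(u)-f(v))^2.
\]
\item Some union of $O(\log n)$ sets $N(x)$ is resolving.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim was shown above. Every color has $D\le n^{-\gamma/2}$, so Lemma~\ref{lem:diameter} gives the second. For the third, apply the second with $R\subseteq N$.

(2) There are $\nu^j$ walks from $u$, and each of the $n-\nu$ nonneighbors of $u$ ends the same number of them.

(3) The quantity is symmetric in $u,v$, depends only on the color, and satisfies the triangle inequality. By (2) it is at least $n_M-2\rho\nu$ on nonadjacent pairs. Now use (1).

(4) The size of $A(u,v)$ is constant and positive on $R$, and $|R(u)\cap N(y)|$ is the same for all $y\not\sim u$.

(5) Join a uniformly random pair by a uniformly random geodesic in $R$. For endpoints of a given color, the number of geodesics is constant. The total number of these geodesics having a given edge in a given position is an entry of a matrix in the adjacency algebra. So all undirected edges of $R$ have the same expected load. Apply (1) and Cauchy--Schwarz.

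(6) Let $u\ne v$. By (3), each $y\in A(u,v)\sm\{v\}$ has at least $c\nu$ neighbors $x\not\sim v$. By (2), each such $x$ arises from at most $2\rho\nu$ vertices $y$. Hence $N(x)$ meets $A(u,v)$ for at least $cn$ vertices $x$. Now choose the vertices $x$ at random.
\end{proof}

We will prove Theorem~\ref{thm:main} by contradiction. From now on $\gamma$ is fixed, and $\X$ ranges over a sequence of $\gamma$-sparse PCCs with $n\to\infty$. Limits are taken along a fixed nonprincipal ultrafilter, and constants may depend on the sequence. Thus every nonnegative quantity is either $o(1)$ or at least some $c>0$.

``Almost all'' means all but a proportion $o(1)$. Estimates without this qualification are uniform. We will use the usual diagonal argument to let a fixed parameter tend slowly to its limit.

Let $u\ne v$ and $A=A(u,v)$, and regard $N$ as a matrix. By Lemma~\ref{lem:basic}(2), a vertex of $A$ has $o(\nu)$ neighbors in $N(u)$, and a vertex of $A(v,u)$ has $o(\nu)$ neighbors in $N(v)$. So the number of adjacent ordered pairs in $A$ is
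\[
N^3(v,v)-N^3(u,v)+o(\nu^2).
\]
Up to $o(\nu^2)$, this depends only on $\chi(u,v)$ and is unchanged by transposition. We call the color $\chi(u,v)$ \emph{linear} if $A$ contains only $o(\nu^2)$ nonadjacent pairs.

\begin{lemma}\label{lem:motion}
Suppose $\X$ has no linear color. Let $F\subseteq V$ contain almost all vertices. Let $F'$ be the set of vertices that are distinguished from each other vertex by some element of $F$. Then $F'$ is resolving. In particular, an automorphism fixing almost all vertices is trivial.
\end{lemma}

\begin{proof}
Suppose no element of $F'$ distinguishes $w'\ne w$. Then $A(w',w)$ is disjoint from $F'$. So for each $x\in A(w',w)$ there is $x'\ne x$ with $A(x',x)\cap F=\emptyset$.

At most $2\rho\nu^3$ triples $(x,z,z')$ have $z,z'\in N(w)\cap N(x)$ and $z\not\sim z'$. Hence, for almost all $x\in A(w',w)$, the set $N(w)\cap N(x)$ contains $o(\nu^2)$ nonadjacent pairs. The set $A(x',x)$ contains at least $c\nu^2$ of them, so it has at least $c\nu$ elements outside $N(w)$.

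We obtain $c\nu^2$ walks of length $2$ from $w$ to nonneighbors of $w$ outside $F$. But there are at most $2\rho\nu|V\sm F|=o(\nu^2)$ such walks.
\end{proof}

\section{Linear colors}\label{sec:linear}

In this section we assume $\X$ has a linear color, and we prove the following.

\begin{proposition}\label{prop:linear}
Either $\X$ is $O(\log n)$-split or $\X$ is a Cameron sandwich. In both cases its WL dimension is $O(\log n)$.
\end{proposition}

\begin{lemma}\label{lem:points}
There are a constant $s\ge2$ and a set $\Omega$ of $q=\Theta(1/\rho)$ points such that $V$ can be identified with a family of $s$-subsets of $\Omega$, with the following properties.
\begin{enumerate}
\item Each point lies in $(1+o(1))\nu/s$ vertices, and each pair of points lies in $o(\nu)$ vertices.
\item $|N(u)\cap N(v)|=(|u\cap v|/s+o(1))\nu$. In particular $\chi(u,v)$ determines $|u\cap v|$.
\item $n\ge cq^s$.
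\item $u\sim v$ if and only if $u\cap v\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the union of a linear color and its transpose. For $(u,v)\in R$, the set $A=A(u,v)$ has a fixed size $\sigma\ge c\nu$ and at most $\eta\nu^2$ nonadjacent ordered pairs, where $\eta=o(1)$. Let $\tau=(\eta+\rho)^{1/4}$, and define the \emph{star} of $(u,v)$ to be
\[
B=\{z:|N(z)\cap A|\ge\tau\nu\}.
\]
Any two elements of $B$ are joined by at least $(\tau^2-\eta)\nu^2$ walks of length $3$. So $B$ is a clique, by Lemma~\ref{lem:basic}(2).

The star contains $v$ and almost all of $A$, and it does not contain $u$. Also $B\sm A\subseteq N(u)\cap N(y)$ for any $y\in A\cap B$, so $|B\sm A|=o(\nu)$. It follows that a vertex outside $B$ has $o(\nu)$ neighbors in $B$. Hence distinct stars meet in $o(\nu)$ vertices, and each vertex lies in $O(1)$ stars.

Any star containing $v$ but not $u$ lies almost entirely in $A$, so it equals $B$. Thus a step in $R$ loses exactly one star and gains exactly one, and all vertices lie in the same number $s$ of stars.

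The part of $N(u)$ not covered by the stars through $u$ changes by $o(\nu)$ vertices at each step. A nonneighbor of $u$ can be reached in $O(1)$ steps, so this part has size $o(\nu)$. Let $\Omega$ be the set of stars, and send each vertex to the set of stars containing it. Then (1) and (2) follow, and the map is injective by Lemma~\ref{lem:basic}(3). Since $\nu\to\infty$, we have $s\ge2$. Double counting gives $q=\Theta(1/\rho)$.

Consider the lazy random walk on $R$. By Lemma~\ref{lem:basic}(5) its spectral gap is at least $c$. By Lemma~\ref{lem:basic}(4), a step introduces any given new point with probability at most $s/n_R=O(1/q)$.

Apply the spectral gap to the indicators of the stars. For some bounded $t$, the stationary walk is disjoint from its starting vertex after $t$ steps with probability at least $1/2$. The probability of reaching a given disjoint vertex in $t$ steps is $O(q^{-s})$. This proves (3).

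Intersecting vertices are adjacent because stars are cliques. Suppose $u\sim y$ and $u\cap y=\emptyset$. With probability $1-o(1)$, a walk of suitable length $O(\log n)$ from $u$ stays disjoint from $y$ and ends at a nonneighbor of $y$.

So there is a color $a\subseteq N$, consisting of disjoint pairs, such that some nonneighbor of $y$ has an $R$-neighbor in $a(y)$. By coherence every nonneighbor of $y$ has one. Hence $n-\nu\le n_asq$, and $n_a\ge c\nu$. But $a(y)$ is not covered by the stars through $y$, a contradiction.
\end{proof}

Let $H$ be the relation $|u\sm v|=1$. It has valency at most $sq$, so by Lemma~\ref{lem:basic}(4) it is a union of boundedly many colors, each of valency at least $cq$. Call such a color a \emph{twin color} if its pairs $(u,v)$ satisfy
\[
\#\{x:|x\sm u|=|x\sm v|=j,\ \chi(x,u)\ne\chi(x,v)\}=o(q^j)\qquad(1\le j\le s).
\]
Let $S$ be the union of the twin colors. We abbreviate $\kappa\cup\{p\}$ to $\kappa p$.

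On the vertices containing a given $(s-1)$-set, the union of $S$ and the diagonal is an equivalence relation. We call its nonsingleton classes \emph{lines}. The size of the line through $(u,v)\in S$ differs by $O(1)$ from $|S(u)\cap S(v)|$, which depends only on the color. A vertex is on at most $s$ lines and each color has valency at least $cq$, so every line has size at least $cq$.

The number of lines through $u$ is
\[
\sum_{v\in S(u)}|S(u)\cap S(v)|^{-1}+o(1),
\]
so it does not depend on $u$.

\begin{lemma}\label{lem:twins}
Either $\X$ is $O(\log n)$-split or the following hold.
\begin{enumerate}
\item Every vertex lies on $s$ lines.
\item If $(\kappa p,\kappa p')\in S$ and $p,p'\notin x$, then $\chi(x,\kappa p)=\chi(x,\kappa p')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say an $(s-1)$-set $\kappa$ avoiding $p$ and $p'$ \emph{separates} them if exactly one of $\kappa p,\kappa p'$ is a vertex, or both are vertices and $(\kappa p,\kappa p')\notin S$.

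Suppose first that every two points are separated by at least $cq^{s-1}$ sets. Then a random tuple of $2s-1$ points, with probability at least $c$, avoids $p,p'$ and contains a witness. A witness is either a separating set $\kappa$ of the first kind, or one of the second kind together with all the points of a vertex $x$ that distinguishes $\kappa p$ and $\kappa p'$. So some $O(\log n)$ points contain a witness for every pair.

Every point $p$ is the intersection of two vertices $a,b$. Then $p\in x$ if and only if $|N(a)\cap N(b)\cap N(x)|\ge\nu/2s$, so membership is expressible with boundedly many variables. Individualize two such vertices for each chosen point. If $w\ne w'$ were still equivalent, then a point $p\in w\sm w'$ would be equivalent to a point $p'\in w'$. The witness for $p,p'$ rules this out. So $\X$ is $O(\log n)$-split.

Otherwise some two points $p,p'$ are separated by $o(q^{s-1})$ sets. Choose $(u,v)=(\kappa p,\kappa p')$ in a twin color $a$. Almost every $x\in A(u,v)$ meets $v$ in $p'$ alone and is $S$-related to $(x\sm\{p'\})p$. Such an $x$ lies on a line through $x\sm\{p'\}$, so it has an $S$-neighbor disjoint from $v$.

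This last property depends only on $\chi(x,v)$. By coherence it holds for almost all $x\in A(u,v)$, for \emph{every} $(u,v)\in a$. Since $a$ is strongly connected, every point $z$ is the point of $v\sm u$ for some $(u,v)\in a$. Hence, for every $z$, almost every vertex $x\ni z$ lies on a line through $x\sm\{z\}$. So some vertex lies on $s$ lines, and (1) follows.

By (1), any point of a vertex can be replaced along $S$ in at least $cq$ ways. Let $\chi(u,x)=a$, with $|x\sm u|=j\ge1$. By replacing the points of $x\cap u$ we find a vertex $w\supseteq x\sm u$ that is disjoint from $u$. By coherence, every $w$ disjoint from $u$ contains $x'\sm u$ for some $x'\in a(u)$. Thus $n-\nu\le n_aq^{s-j}$, and $n_a\ge cq^j$.

The total number of triples $(u,x,x')$ with $(x,x')\in S$, $|x\sm u|=|x'\sm u|=j$ and $\chi(u,x)\ne\chi(u,x')$ is $o(nq^{j+1})$. By coherence and the bound on $n_a$, each pair $(u,x)$ extends to only $o(q)$ of these triples.

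Now suppose $x$ is a counterexample to (2), with $|x\sm\kappa|=j$. Replace the points of $x\sm\kappa$ one at a time by points outside $\kappa\cup\{p,p'\}$. At each step at least $cq$ choices preserve the colors to both $\kappa p$ and $\kappa p'$. This gives $cq^j$ counterexamples, contrary to the definition of a twin color.
\end{proof}

For the next lemma assume (1) and (2) of Lemma~\ref{lem:twins}. Fix an $(s-2)$-set $\kappa$. Regard the vertices containing $\kappa$ as edges of a graph on $\Omega\sm\kappa$, and let $\Gamma$ be a connected component of $S$ on this set of edges. We view $\Gamma$ as a graph with no isolated points. Its minimum degree is at least $cq$.

\begin{lemma}\label{lem:link}
The graph $\Gamma$ is complete or complete bipartite, and any two of its edges that share a point are $S$-related.
\end{lemma}

\begin{proof}
We first show that all disjoint pairs of edges $(e,f)$ have the same color. By Lemma~\ref{lem:twins}(2), the color is unchanged by an $S$-step on either edge that keeps the two disjoint.

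Suppose $f$ and $f'$ avoid $e$ and are joined by a bounded $S$-path. Moving $e$ off that path shows that $\chi(e,f)=\chi(e,f')$. Given an arbitrary $S$-path, move each of its edges off $e$ in two steps and apply the bounded case. Thus $\chi(e,f)$ does not depend on $f$, and by symmetry it does not depend on $e$.

For a point $z\notin e$, let $F_e(z)\in\{0,1,2\}$ be the number of $S$-neighbors of $e$ in $\Gamma$ that contain $z$. If $zz'$ is an edge disjoint from $e$, then $F_e(z)+F_e(z')$ is the number of $S$-neighbors of $e$ that are $H$-neighbors of $zz'$. So
\begin{equation}\label{eq:link}
F_e(z)+F_e(z')=I
\end{equation}
for a constant $I$. Some disjoint pair is at $S$-distance $2$, so $I>0$. Hence any two disjoint edges are joined by an edge, and $\Gamma$ stays connected when boundedly many points are deleted.

If $I=4$ then $F_e\equiv2$ for all $e$, and we are done. Suppose $F_e\equiv1$ for all $e$. Then the two lines through $e$ partition the points of $\Gamma$. An $S$-step preserves one part and hence also the other, so again we are done.

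In the remaining case $I\le3$ and some $F_e$ is not constant. Write $e=lr$. By \eqref{eq:link}, $\Gamma-l-r$ is bipartite, and $F_e$ takes values $a>b$ on its sides $X$ and $Y$. Without loss of generality $e'=lz$ is an $S$-neighbor of $e$, with $z\in X$.

If $a=1$ then $b=0$ and $I=1$. But the two lines through $e'$ supply points $x\in X$ and $y\in Y$ with $F_{e'}(x),F_{e'}(y)\ge1$. These are joined by an odd path avoiding $l,r,z$, which contradicts \eqref{eq:link}.

If $a=2$, then $lx$ and $rx$ are $S$-related to $e$ for all $x\in X$. So $F_{e'}=1$ on $X\sm\{z\}$, and $F_{e'}=I-1$ on $Y\cup\{r\}$. The same holds with $l$ and $r$ interchanged. Let $y\in Y$. If $I=3$, it follows that $ly$ and $ry$ are both $S$-related to $e$, contrary to $b=1$. If $I=2$ then $b=0$, so $zy$ is $S$-related to both $zl$ and $zr$. Then $F_{e'}(r)=2$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
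Assume (1) and (2) of Lemma~\ref{lem:twins}. For $p\in u$, consider the set of points outside $u$ that can replace $p$ along $S$. By Lemma~\ref{lem:link}, for two points of $u$ these sets are equal or disjoint. Adjoin to each such set the points of $u$ that it belongs to. This gives disjoint sets $C_1,\dots,C_d$, and by the same lemma they are unchanged by an $S$-step. Since $S$ is connected, $V$ consists of all sets with $k_i$ points in each $C_i$, for some $k_1,\dots,k_d$. Moreover $S=H$.

By Lemma~\ref{lem:twins}(2), $\chi(u,x)=\phi(u\cap x)$ for some function $\phi$. We claim that $\phi(\lambda p)=\phi(\lambda p')$ whenever $p,p'\notin\lambda$ lie in the same $C_i$. Choose $u\supseteq\lambda p$ and $x$, both avoiding $p'$, with $u\cap x=\lambda$. Let $v$ be obtained from $u$ by replacing $p$ with $p'$, so that $\chi(u,x)=\chi(v,x)$.

The multiset of colors $\chi(u,w)$, for $w\in H(x)$ with $|w\cap u|=|\lambda|+1$, is determined by $\chi(u,x)$. Compare it with the corresponding multiset for $v$. All terms agree, except that a positive number of copies of $\phi(\lambda p)$ are replaced by copies of $\phi(\lambda p')$. This proves the claim.

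Hence $\bigotimes_i\J(|C_i|,k_i)\le\X$. By primitivity $H$ is a single color. A pair in $H$ that differs in $C_i$ has $|C_i|-2$ common $H$-neighbors, so all the $C_i$ have the same size $m$. By Lemma~\ref{lem:points}(1), the $k_i$ have a common value $k$.

Eberhard and Muzychuk~\cite{EM} proved that, for $m\ge m_0(k,d)$, a PCC with $\J(m,k)^d\le\X$ is either a Cameron sandwich or a Hamming sandwich whose coordinates are groups of $e$ factors, for some $e\mid d$. In the second case, all pairs differing in just one given group have the same color. Lemma~\ref{lem:points}(2) then forces $k=e=1$. So in both cases $\X$ is a Cameron sandwich.

It remains to bound the WL dimension of this sandwich. Let $\X'$ have the same theory as $\X$ in $C\log n$ variables, with $C$ large. Then $\X'$ is a PCC with the same intersection numbers, so the argument above applies to it. If it is split, then $\X'\cong\X$.

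Otherwise $\X'$ is a sandwich with the same $m,k,d$, since $s=kd$, $m$ and $n_H=s(m-k)$ are determined by the intersection numbers. Restrict $\X$ to $2k+1$ points in each $C_i$. This bounded substructure has a color-preserving copy in $\X'$. Fix one of its vertices $u$.

Under $H$, the $H$-neighbors of $u$ in the substructure form $d$ separate $k\times(k+1)$ rook graphs. In $\X'$, the neighbors of the image of $u$ form $d$ separate $k\times(m-k)$ rook graphs. The image of a small rook graph meets every row of a large one, so different small graphs go into different large ones. This matches up the coordinates of $\X$ and $\X'$.

If $x$ has distance vector $(a_i)$ from $u$, then exactly $a_i^2$ neighbors of $u$ in the $i$th rook graph are closer to $x$. So the distance vector $(a_i')$ of the images satisfies $a_i'\ge a_i$. The sums are equal, so the vectors are equal. Every vector occurs in the substructure, and therefore $\X'\cong\X$.
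\end{proof}

\section{Types}\label{sec:types}

We will need to individualize blocks as well as vertices. A \emph{type system} of depth $K$ consists of a finite set $W\supseteq V$ and an equivalence relation $\equiv$ on $W^j$ for each $j\le K$, subject to three conditions.
\begin{enumerate}
\item Equivalence is preserved by permuting, deleting and repeating coordinates.
\item The diagonal of $W^2$, the set $V$, and each color of $\X$ are unions of equivalence classes.
\item If $a\equiv b$ have length less than $K$, there is a permutation $w\mapsto w'$ of $W$ with $(a,w)\equiv(b,w')$ for all $w$.
\end{enumerate}
The basic example is $K$-equivalence on $W=V$.

The \emph{orbit} of $w$ over a tuple $a$ is $\{w':(a,w')\equiv(a,w)\}$. No group is involved. If the orbit is $\{w\}$, we say $a$ \emph{determines} $w$. A set or relation is \emph{invariant} over $a$ if it is a union of equivalence classes over $a$. When no tuple is mentioned, $a$ is empty. Finite sets are treated as tuples in some fixed order.

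By (3), determination is transitive, and the pairs in any orbit form a homogeneous coherent configuration.

Two \emph{operations} produce a new type system from an old one, each lowering the depth by one.
\begin{enumerate}[(a)]
\item We may \emph{fix} an element $p$. The tuples $a$ and $b$ are then equivalent if $(p,a)\equiv(p,b)$.
\item We may \emph{adjoin} the blocks of an invariant partition of an invariant set, as new elements of $W$. Two tuples are then equivalent if their blocks can be replaced by representatives so as to give equivalent tuples.
\end{enumerate}
In (b), transitivity follows from (3) by changing one representative at a time. Condition (3) persists because equivalent blocks have the same size.

All our systems are obtained from $K$-equivalence by these operations. So every element of $W$ is represented, through a chain of blocks, by a vertex, and that vertex determines it. Induction on the operations gives the following fact: if a set of fixed elements determines every vertex in the new system, then vertices representing all the fixed elements do so in the original one.

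A tuple $f$ \emph{cuts} an orbit over $a$ if that orbit is no longer a single orbit over $(a,f)$.

\begin{lemma}\label{lem:halving}
Let $\mathcal F$ be a family of tuples that is invariant over $a$, and let $w$ have an orbit of size at most $n$. Provided the depth suffices, there are $f_1,\dots,f_j\in\mathcal F$, with $j\le\log_2n$, such that no member of $\mathcal F$ cuts the orbit of $w$ over $(a,f_1,\dots,f_j)$.
\end{lemma}

\begin{proof}
Suppose $f$ cuts the current orbit, and let $w'$ lie in a smallest part. There is $f'$ such that $(w,f')$ is equivalent to $(w',f)$ over the current parameters. Then $f'\in\mathcal F$, and adding it at least halves the orbit of $w$.
\end{proof}

In particular, an invariant resolving set contains, for each vertex, at most $\log_2n$ elements that determine it. Call a tuple \emph{short} if its length is $n^{o(1)}$. An invariant set $Z\subseteq W$ \emph{spans} if every vertex is determined by a short tuple from $Z$.

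\section{Edges}\label{sec:edges}

In this section and the next two we assume that $\X$ has no linear color. Choose a nondiagonal color minimizing $|A(u,v)|$, and let $R$ be its union with its transpose. From now on an \emph{edge} is a pair $e=(u,v)\in R$, with \emph{tail} $u$, \emph{head} $v$ and reverse $e^*=(v,u)$. Decorations carry over, so that $e_i=(u_i,v_i)$, for example. Random edges are uniform, and $\Pr(\fE)$ is the proportion of edges in $\fE$. Put
\[
\sigma=|A(e)|\ge c\nu,\qquad\theta=\nu-\sigma.
\]
Distinct vertices have at most $\theta$ common neighbors, with equality for edges.

\begin{lemma}\label{lem:biclique}
Let $O$ and $P$ be nonempty sets of vertices with $v\in O$ and $(P\cup\{u\})\times O\subseteq R$. Put
\[
\alpha=\E_{u'\in P}|N(u')\cap A(u,v)|/\sigma,\qquad
\beta=\E_{u'\in P}|A(v,u')\cap N(O)|/\sigma.
\]
Suppose $\alpha+\beta+\beta|O|/|P|=o(1)$. Then, for almost all pairs $(v',y)$ with $v'\in O$ and $y\in A(u,v')$, the vertex $v'$ is the only neighbor of $y$ in $O$.
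\end{lemma}

\begin{proof}
Let $f(y)=|N(y)\cap O|/|O|$ and $g(y)=|N(y)\cap P|/|P|$. By the choice of $R$,
\[
\|f\|^2\le\theta+\sigma/|O|,\qquad\|g\|^2\le\theta+\sigma/|P|,\qquad\langle f,g\rangle=\theta.
\]
Hence $\|f-g\|^2\le\sigma/|O|+\sigma/|P|$.

Outside $N(O)$ we have $f=0$. There $g$ has total mass $(1-\beta)\sigma$, and its nonzero values are at least $1/|P|$. So this region contributes at least $(1-\beta)\sigma/|P|$ to $\|f-g\|^2$. With $Y=N(O)\sm N(u)$ we obtain
\begin{equation}\label{eq:biclique}
\sum_{y\in Y}(f(y)-g(y))^2\le(1+o(1))\sigma/|O|.
\end{equation}

The function $f/\sigma$ is a probability distribution on $Y$. It is the distribution of $y$ in a random pair $(v',y)$ as in the statement. Since $\sum_Yg\le(\alpha+\beta)\sigma$, we have $\E[g/f]=o(1)$ under this distribution. Inequality \eqref{eq:biclique} reads
\[
\E\bigl[|N(y)\cap O|\,(1-g/f)^2\bigr]\le1+o(1).
\]
As $|N(y)\cap O|$ is a positive integer, it equals $1$ with probability $1-o(1)$.
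\end{proof}

The next lemma will supply a large set $P$. It says that the sets $N(u)\cap N(v)$, for $u\in R(v)$, have few essentially different values.

\begin{lemma}\label{lem:compact}
For every $\zeta>0$ there is $c>0$ with the following property. Let $\fE$ be a set of edges. For each $(v,u)\in\fE$ outside a set of probability at most $\zeta$, there are at least $cn_R$ vertices $u'$ such that
\[
(v,u')\in\fE\quad\text{and}\quad|N(u')\cap A(u,v)|\le\zeta\nu.
\]
\end{lemma}

\begin{proof}
If $\theta\le\zeta\nu$, the inequality always holds, and we can take $c=\zeta$. So assume $\theta>\zeta\nu$. Choose a random edge $(v,u)$, and then choose $x_1,x_2,\dots$ independently and uniformly in $N(u)\cap N(v)$. Fix a large integer $J$.

For $j<J$ let $p_j$ be the conditional distribution of $x_{j+1}$ given $x=(x_1,\dots,x_j)$. Let $Y_j=\{y:p_j(y)\ge n^{\gamma/2-1}\}$, a set of size $o(n)$ that depends only on $x$. We always have
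\[
p_j\le1/\theta\qquad\text{and}\qquad\prod_{j<J}\theta p_j(x_{j+1})\ge n^{-2}.
\]
If $x_{j+1}\notin Y_j$, the corresponding factor is $O(n^{-\gamma/2})$. So this happens for at most $5/\gamma$ indices, and we can fix $j<J$ with $\Pr(x_{j+1}\notin Y_j)\le5/(\gamma J)$.

Given $(v,x)$, the vertex $u$ is uniform in $Q=R(v)\cap N(x_1)\cap\dots\cap N(x_j)$. Let $u'$ be an independent sample from $Q$. The distribution of $(u',v,x)$ is at most $\zeta^{-J}$ times the distribution in which, given $u'$, the $x_i$ are uniform in $N(u')$ and independent of $v$. So Lemma~\ref{lem:basic}(4) gives $\E|A(u',v)\cap Y_j|=o(\nu)$. Therefore
\[
\Pr(x_{j+1}\not\sim u')\le5/(\gamma J)+o(1).
\]
By symmetry between $u$ and $u'$, the same bound holds for $\E|N(u')\cap A(u,v)|/\theta$.

Let $\eta=\zeta/3$ and take $J$ large. Each of the following events has probability at most $\eta$:
\begin{itemize}
\item more than $\eta|Q|/2$ vertices $u'\in Q$ have $|N(u')\cap A(u,v)|>\zeta\nu$;
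\item $(v,u)\in\fE$, but fewer than $\eta|Q|$ vertices $u'\in Q$ have $(v,u')\in\fE$;
\item $|Q|<\eta\zeta^jn_R$.
\end{itemize}
For the last one, note that $x$ takes at most $\nu^j$ values given $v$, and a value has probability $\theta^{-j}|Q|/n_R$. Thus $c=\eta^2\zeta^J/2$ works.
\end{proof}

Two edges $e$ and $e'$ are \emph{linked} if $v\sim v'$ and none of $(u,u')$, $(u,v')$, $(v,u')$ is adjacent. Let $L(e,e')$ be $1/\rho$ if they are linked and $0$ otherwise. For sets of edges define
\[
L(e,\fF)=\E_{e'}L(e,e')1_\fF(e'),\qquad L(\fE,\fF)=\E_e1_\fE(e)L(e,\fF).
\]
Note that $L(e,R)\le1$. A \emph{turn} is a triple $(e_1,e_2,e_3)$ in which $e_2$ is linked to both $e_1$ and $e_3$, and $v_1\not\sim v_3$.

\begin{lemma}\label{lem:turns}
\leavevmode
\begin{enumerate}
\item There is a constant $\ell>0$ such that $L(e,R)=\ell+o(1)$ for every edge $e$.
\item Let $\fU$ be a set of edges with $\Pr(\fU)\ge c$ and $L(\fU,R\sm\fU)=o(1)$. Suppose $\fG\subseteq\fU$ contains the reverse of every edge in $\fU\sm\fG$. Then a random triple of edges is a turn in $\fG^3$ with probability at least $c'\rho^2$, for some $c'>0$.
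\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_\tau$ be the set of pairs with at least $\tau\nu$ common neighbors. For fixed $\tau>0$ we have $T_\tau\subseteq N$. By Lemma~\ref{lem:basic}(2), the set $T_\tau(y)$ contains at most $2/\tau$ pairwise nonadjacent vertices. The weighted form of Tur\'an's theorem therefore gives:
\begin{equation}\label{eq:turan}
\text{two independent samples from any distribution on $T_\tau(y)$}
\end{equation}
are adjacent with probability at least $\tau/2$.

Let $\phi(\tau)=\lim n_{N\sm T_\tau}/\nu$. Put $N_0=N\sm T_{\tau_0}$, where $\tau_0\to0$ slowly enough that $n_{N_0}/\nu\to\phi(0+)$. We claim that, for all $u$ and $v$,
\begin{equation}\label{eq:noise}
|N_0(v)\cap N(u)\sm N_0(u)|=o(\nu).
\end{equation}
Otherwise $|N_0(v)\cap T_\tau(u)|\ge c\nu$ for some fixed $\tau$. By \eqref{eq:turan}, some element of $N_0(v)$ then has at least $c\nu$ neighbors in $N(v)$, contrary to the definition of $N_0$.

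Let $M$ be $N$, or let $M$ be $N_0$ if $\phi(0+)>0$. Let $L_M$ be the restriction of $L$ to pairs with $(v,v')\in M$, and define
\[
\Delta(e,e')=M(v,v')-M(u,v')-M(v,u')+M(u,u').
\]
Consider the $2\times2$ array of adjacencies between the ends of two random edges. By Lemma~\ref{lem:basic}(4), with probability $1-O(\rho^2)$ its nonzero entries form a rectangle. By \eqref{eq:noise}, with probability $1-o(\rho)$ they lie either all in $M$ or all outside $M$. Apart from these exceptions, $\Delta$ vanishes unless there is exactly one adjacency. Thus, with an error of mean absolute value $o(1)$,
\begin{equation}\label{eq:second}
\Delta(e,e')/\rho\approx L_M(e,e')-L_M(e^*,e')-L_M(e,e'^*)+L_M(e^*,e'^*).
\end{equation}
Applying Lemma~\ref{lem:basic}(5) in each variable gives $\E\Delta^2\ge c\rho$. Hence $L_M(R,R)\ge c$.

Dropping the condition $u\not\sim u'$ changes $L_M(e,R)$ by $O(\rho)$, and the resulting quantity depends only on the color of $e$. If $u'$ is adjacent to neither $u$ nor $v$, then $|R(u')\cap M(v)|=|R(u')\cap M(u)|$. Together with \eqref{eq:noise}, this gives $L_M(e,R)=L_M(e^*,R)+o(1)$. So $L_M(e,R)=\ell_M+o(1)$ for a constant $\ell_M>0$. Taking $M=N$ proves (1).

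For (2), let $\fB=\fU\sm\fG$. Then $\Pr(\fG)\ge\Pr(\fB)$, so $\Pr(\fG)\ge c$. There are two cases.

\emph{Case 1: $\phi(0+)>0$.} Take $M=N_0$. We first show that $L_M(\fG,\fG)\ge c$. Suppose not. Then, up to errors $o(1)$,
\[
\ell_M\Pr(\fG)=L_M(\fG,\fB)=\ell_M\Pr(\fB)-L_M(\fB,\fB).
\]
So $L_M(\fB,\fB)=o(1)$, and $\fG$ differs from $\fB^*$ by a set of probability $o(1)$. Let $f=1_\fG-1_{\fG^*}$. By \eqref{eq:second},
\[
\E f(e)f(e')\Delta(e,e')/\rho=-8\ell_M\Pr(\fG)+o(1).
\]
On the other hand, the left side equals $4\langle g,Mg\rangle/(n\nu)$, where $g(v)=\E_{u\in R(v)}f(u,v)$. This function is bounded and has mean zero.

The matrix $M^2$ is constant, and $o(\nu)$, on nonadjacent pairs. Its entries on adjacent pairs have row sums at most $\tau_0\nu^2$. So $\|Mg\|^2=o(n\nu^2)$, and the left side is $o(1)$. This is a contradiction.

By Cauchy--Schwarz, with probability at least $c\rho^2$ a random triple lies in $\fG^3$ and has both $L_M(e_1,e_2)$ and $L_M(e_2,e_3)$ nonzero. If $(v_1,v_2)\in N_0$, then $v_1$ and $v_2$ have $o(\nu)$ common neighbors. So almost all of these triples are turns.

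\emph{Case 2: $\phi(0+)=0$.} Let $\Lambda_y$ be the uniform distribution on the edges $e$ with $y\in A(e)$. Under $\Lambda_y$ the tail is uniform in $V\sm N(y)$, and the head takes each value with probability at most $1/\sigma$. Choosing $y$ uniformly and then $e$ from $\Lambda_y$ is the same as choosing $e$ uniformly and then $y\in A(e)$.

Let $b(e,y)=\Lambda_y\{e'\in\fG:v'\sim v\}$. By \eqref{eq:turan}, the edges $e\in\fG$ with $v\in T_\tau(y)$ and $b(e,y)\le\eta$ have $\Lambda_y$-measure at most $2\eta/\tau$. The edges with $v\notin T_\tau(y)$ have measure $O(\phi(\tau))+o(1)$. By choosing $\tau$ and then $\eta$ small, we can make both quantities as small as we wish.

Choose $e_2$ at random, and then $y_1,y_3\in A(e_2)$ at random. There is no linear color. So with probability at least $c$ we have $e_2\in\fG$, $y_1\not\sim y_3$, and $b(e_2,y_i)>\eta$ for $i=1,3$. Now choose $e_i$ from $\Lambda_{y_i}$. With conditional probability at least $\eta^2$, both edges lie in $\fG$ and have heads adjacent to $v_2$.

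The other requirements for a turn fail with probability $O(\rho)$. For the tails $u_i$ this holds by uniformity. For $v_i\not\sim u_2$ and $v_1\not\sim v_3$ it follows from Lemma~\ref{lem:basic}(2), since $y_i\not\sim u_2$ and $y_1\not\sim y_3$. Finally, each $\Lambda_y$ has density $O(1/\rho)$ with respect to the uniform distribution. This proves (2).
\end{proof}

\section{The transfer argument}\label{sec:transfer}

\begin{proposition}\label{prop:transfer}
Consider a type system of depth at least $n^\gamma$. Let $Z$ be a spanning set, and let $\cP$ be an invariant partition of $Z$ whose blocks have been adjoined. Then there is $\cD\subseteq\cP$, with $|\cD|\le n^{\gamma/4}$, such that
\[
\cA(\cD)=\cP\cup\bigcup\cD
\]
spans once the elements of $\cD$ are fixed.
\end{proposition}

Thus $\cA(\cD)$ consists of the names of all the blocks, together with the contents of the blocks in $\cD$.

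\begin{proof}
A \emph{stage} is a pair $(\cD,\omega)$ with $\cD\subseteq\cP$, $|\cD|\le n^{\gamma/8+o(1)}$ and $\omega=n^{o(1)}$. A vertex is \emph{known} at this stage if it is determined by $\cD$ together with at most $\omega$ elements of $\cA(\cD)$. Known vertices remain known when the stage is enlarged.

For each vertex $u$, choose a short tuple from $Z$ that determines it, and let $[u]$ be the tuple of the corresponding blocks. Let $U(u)$ be the orbit of $u$ over $[u]$. Every element of $U(u)$ is determined by a short tuple from the same blocks. So all of $U(u)$ becomes known when $[u]$ is added to $\cD$ and $\omega$ is increased suitably.

\medskip\noindent\emph{Step 1: thin orbits.}
We find a stage $(\cD_0,\omega_0)$ and, for each $u$, a short tuple $t(u)$ from $\cA(\cD_0)$ containing $[u]$, such that the orbit $O(u)$ of $u$ over $(\cD_0,t(u))$ satisfies
\begin{equation}\label{eq:thin}
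\E_u|N(O(u))|=o(n).
\end{equation}

Let $u_1,\dots,u_J$ be random vertices, where $J=\lceil\log^2n\rceil$. For each vertex $y$, start with the set $X_y=V$. At time $i$, check whether some $u'\in U(u_i)\cap N(y)$ has $|X_y\cap N(u')|\le|X_y|/2$. If so, replace $X_y$ with $X_y\cap N(u')$. Since $y\in X_y$ throughout, there are at most $\log_2n$ replacements.

Hence there are a time and an outcome at which, for almost all $(u,y)$, the vertex $u$ would cause no replacement of $X_y$. Stop there, and let $\cD_0$ consist of the blocks in the tuples $[u_i]$. Put
\[
Q_y=\{z:|N(z)\cap X_y|>|X_y|/2\}.
\]
Then $|Q_y|\le2\nu$, and $U(u)\cap N(y)\subseteq Q_y$ for almost all $(u,y)$. Moreover $Q_y$ is invariant over $\cD_0$ and a tuple from $\cA(\cD_0)$ of length at most some $\omega_0=n^{o(1)}$.

By Lemma~\ref{lem:halving}, we can extend $[u]$ to a short tuple $t(u)$ such that no tuple of this length from $\cA(\cD_0)$ cuts $O(u)$. Each $Q_y$ then either contains $O(u)$ or is disjoint from it. So, for almost all $(u,y)$, the condition $y\in N(O(u))$ implies $u\in Q_y$. This proves \eqref{eq:thin}.

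\medskip\noindent\emph{Step 2: solved edges.}
By random sampling, choose for each $u$ a set $I(u)\subseteq N(u)$ of size at most $\lceil\log^2n\rceil$ with the following property. If $z$ and $z'$ have the same neighbors in $I(u)$, then $|N(u)\cap N(z)\sm N(z')|=o(\nu)$. Let $\cD(u)$ consist of the blocks in $[u]$ and in the tuples $[z]$, for $z\in I(u)$.

An edge $(u,v)$ is \emph{solved} at the stage $(\cD,\omega)$ if $v$ is known at $(\cD\cup\cD(u),\omega)$. By a diagonal argument, some stage maximizes the limiting proportion of solved edges. We may assume it contains the stage of Step 1. From now on ``solved'' refers to this maximal stage, and $\fU$ is the set of unsolved edges. Thus
\begin{equation}\label{eq:maximal}
\text{a larger stage solves only a subset of $\fU$ of probability $o(1)$.}
\end{equation}

For a vertex $w$, choose $u\not\sim w$ uniformly and then $v\in R(u)\cap N(w)$ uniformly. Let $\lambda_w$ be the distribution of $v$. Let $\lambda_w^+$ be the part of this measure coming from solved edges $(u,v)$. We have $\lambda_w^+\le\lambda_w\le1/\sigma$ pointwise.

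Choose $\lceil\log^2n\rceil$ random vertices $u_i$, and add the sets $\cD(u_i)$ to $\cD$. For each $w$ and each $u_i\not\sim w$, choose $v_i\in R(u_i)\cap N(w)$ at random, and keep it if $(u_i,v_i)$ is solved. This gives a set $\Sigma(w)\subseteq N(w)$ of known vertices. By the union bound, we may assume that $\Sigma(w)$ meets every set of the form
\[
A(z,w)\sm N(w')\qquad\text{or}\qquad\{x:\chi(x,w)\ne\chi(x,w')\}
\]
whose $\lambda_w^+$-measure is at least $10/\log n$.

We make the following claim, for each fixed $a>0$.
\begin{itemize}
\item[$(*)$] Suppose the edge $e=(u,v)$ satisfies $L(e,R\sm\fU)\ge a$, and the vertex $z$ satisfies $|N(u)\cap N(v)\sm N(z)|\le a\sigma/2$. Then $v$ is determined by $\Sigma(v)$ and $I(z)$.
\end{itemize}
Indeed, $\lambda_v^+(A(e))\ge L(e,R\sm\fU)\ge a$. Let $v'$ be in the orbit of $v$ over these two sets. Since $v'$ is adjacent to all of $\Sigma(v)$, it has at least $(a-o(1))\sigma$ neighbors in $A(e)$. By the choice of $I(z)$, it has at least $\theta-a\sigma/2-o(\nu)$ neighbors in $N(u)\cap N(v)$. So $v$ and $v'$ have more than $\theta$ common neighbors, and $v'=v$.

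Taking $z=u$ in $(*)$ and using \eqref{eq:maximal}, we obtain
\begin{equation}\label{eq:closed}
L(\fU,R\sm\fU)=o(1).
\end{equation}
By Lemma~\ref{lem:turns}(1), all solved edges $e$ outside a set of probability $o(1)$ therefore have $L(e,R\sm\fU)\ge\ell/2$. Call these edges \emph{well solved}.

\medskip\noindent\emph{Step 3: good edges.}
Let $e=(u,v)$ and $y\in A(e)$. Call $(e,y)$ \emph{good} if $v$ is determined by $y$, the set $\cD\cup\cD(u)$, and a short tuple from $\cA(\cD\cup\cD(u))$. The bound on the length of the tuple will be uniform.

Let $U$ and $U'$ be the orbits of $u$ and $v$ over the tuple $h=(\cD_0,t(u),t(v))$. Call $e$ \emph{good} if either
\begin{enumerate}[(a)]
\item $|U|\ge|U'|$, or
\item $e^*$ is solved.
\end{enumerate}
We claim that, with probability $1-o(1)$, a random pair $(e,y)$ with $y\in A(e)$ is good whenever $e$ is good.

In each case we apply Lemma~\ref{lem:biclique}. The set $O$ will be the orbit of $v$ over parameters that include $u$ and are available in the definition of a good pair. Since $O$ is an orbit, the conclusion of the lemma then holds with $v'=v$ for almost all $y\in A(e)$. For these $y$ the pair $(e,y)$ is good.

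In case (a), let $P$ be the orbit of $u$ over $(h,v)$. By Lemma~\ref{lem:halving}, add at most $\log_2n$ elements of $U$ to $(h,u)$ so that no element of $U$ cuts the resulting orbit $O$ of $v$. These parameters are available, because $U\subseteq U(u)$. We have $(P\cup\{u\})\times O\subseteq R$.

Counting the pairs equivalent to $(u,v)$ over $h$ in two ways gives $|O|\le|P||U'|/|U|\le|P|$. Moreover
\[
\alpha\le|A(u,v)\cap N(O(u))|/\sigma,\qquad\beta\le|A(v,u)\cap N(O(v))|/\sigma.
\]
For the second inequality we used that $|A(v,u')\cap N(U')|$ is the same for all $u'\in P$. By \eqref{eq:thin} and Lemma~\ref{lem:basic}(4), both bounds have expectation $o(1)$. So Lemma~\ref{lem:biclique} applies to all these edges outside a set of probability $o(1)$.

In case (b), fix a small $\zeta>0$ and apply Lemma~\ref{lem:compact} to the well solved edges. Outside a set of edges of probability $\zeta+o(1)$, we get a set $P$ of at least $cn_R$ vertices $u'$ such that $(v,u')$ is well solved and $|N(u')\cap N(v)\sm N(u)|\le\zeta\nu$. Apply $(*)$ to the edge $(v,u')$, with $z=u$. It shows that $u'$ is determined by $\Sigma(u')$ and $I(u)$. So every element of $P$ is determined by $\cD\cup\cD(u)$ and a short tuple from $\cA(\cD\cup\cD(u))$.

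By Lemma~\ref{lem:halving}, choose an orbit $O\subseteq R(u)\cap O(v)$ of $v$, over available parameters including $u$, that is not cut by any of these tuples. Then $(P\cup\{u\})\times O\subseteq R$, and $|O|/|P|\le1/c$. We have $\alpha=O(\zeta)$. By Lemma~\ref{lem:basic}(4),
\[
\beta\le\frac{|N(O(v))|}{c(n-\nu)},
\]
which is $o(1)$ for almost all $v$. Letting $\zeta\to0$ slowly proves the claim.

\medskip\noindent\emph{Step 4: almost all edges are solved.}
Suppose instead that $\Pr(\fU)\ge c$, and let $\fG$ be the set of good unsolved edges. If $e\in\fU\sm\fG$, then (a) holds for $e^*$ and $e^*$ is unsolved, so $e^*\in\fG$. By \eqref{eq:closed} and Lemma~\ref{lem:turns}(2), the turns in $\fG^3$ have probability at least $c\rho^2$.

By Step 3, almost all of these turns have the property that all four pairs
\[
(e_1,v_2),\qquad(e_2,v_1),\qquad(e_2,v_3),\qquad(e_3,v_2)
\]
are good. Let $\mathcal T$ be the set of turns with this property. If $(e_1,e_2,e_3)\in\mathcal T$ and $v_1$ is known, then adding $\cD(u_2)$ to $\cD$ and increasing $\omega$ by $n^{o(1)}$ solves $e_3$. Define
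\[
\Phi_{u_2}(e_1,e_3)=\rho^{-2}\Pr_{v_2\in R(u_2)}\bigl((e_1,e_2,e_3)\in\mathcal T\bigr),\qquad\Phi=\E_{u_2}\Phi_{u_2}.
\]
The kernel $\Phi$ is symmetric, and its mean is at least $c$. Since $v_1\not\sim v_3$ in a turn, Lemma~\ref{lem:basic}(2) gives $\Phi\le2$. By Lemma~\ref{lem:basic}(4), for all $u_1,u_2,e_3$,
\begin{equation}\label{eq:column}
\E_{v_1\in R(u_1)}\Phi_{u_2}(e_1,e_3)\le4.
\end{equation}
By successively deleting edges of small degree, we find a constant $a>0$ and a nonempty set $\fE\subseteq\fG$ such that $\E_{e_3}\Phi(e_1,e_3)1_\fE(e_3)\ge a$ for every $e_1\in\fE$.

Suppose $\fF\subseteq\fE$ consists of $fn_R>0$ edges that have a common tail and known heads. Let
\[
g(e_3)=1_\fE(e_3)\,\E_{e_1\in\fF}\Phi(e_1,e_3),
\]
so that $g\le2$ and $\E g\ge a$. By \eqref{eq:column}, $\E_{e_1\in\fF}\Phi_{u_2}(e_1,e_3)\le4/f$. Hence a random $u_2$ joins $e_3$ to $\fF$ by a member of $\mathcal T$ with probability at least $fg(e_3)/4$.

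Take $T=\lceil n^{\gamma/8}\rceil$ independent choices of $u_2$, and add their sets $\cD(u_2)$ to $\cD$. For some outcome, this solves a subset of $\fE$ of probability at least
\[
(a/8)\min(1,Tf).
\]
Choose a tail $u_3$ at which this subset has at least its average density, and add $\cD(u_3)$ to $\cD$. We now have a new set $\fF$, and we can repeat.

We can start with a single edge of $\fE$, making its head known, so that $f\ge1/n$. After $O(1/\gamma)$ repetitions we have a stage that solves a subset of $\fU$ of probability at least $c$. This contradicts \eqref{eq:maximal}.

\medskip\noindent\emph{Step 5: all vertices are known.}
By Step 4, the measure $\lambda_w-\lambda_w^+$ has mass $o(1)$ for almost all $w$. The value $\lambda_w(x)$ depends only on $\chi(w,x)$. The colors on which it is at least $1/2\nu$ carry at least half of the mass, so their union $M\subseteq N$ has valency at least $\sigma/2$.

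By Lemma~\ref{lem:basic}(3), for every $w'\ne w$ the set $M(w)\sm M(w')$ has $\lambda_w$-measure at least $c$. So $\Sigma(w)$ determines $w$ for almost all $w$. After increasing $\omega$, almost all vertices are known.

The set $F$ of known vertices is invariant over $\cD$. Apply Lemma~\ref{lem:motion}, and then apply Lemma~\ref{lem:halving} twice. Each vertex in $F'$ is determined by at most $\log_2n$ elements of $F$, and each vertex is determined by at most $\log_2n$ elements of $F'$. Thus $\cA(\cD)$ spans.
\end{proof}

\section{Descent}\label{sec:descent}

We will use the inequality of Ray-Chaudhuri and Wilson~\cite{RW}: a $4$-design on $m$ points, with block size between $4$ and $m-2$, has at least $\binom m2$ blocks, counted with multiplicity.

\begin{proposition}\label{prop:descent}
Consider a type system of depth at least $n^{4\gamma}/2$, with a spanning set $Z$ such that $n^{3\gamma}\le|Z|\le n$. After $O(n^{3\gamma})$ operations there is a spanning set of size at most $n^{-\gamma/2}|Z|$.
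\end{proposition}

\begin{proof}
Let $b=n^{-\gamma}|Z|$ and $t=\lceil n^\gamma\rceil$. We maintain an adjoined invariant partition $\cP$ of $Z$ whose blocks have size at most $b$. Initially the blocks are singletons. Let $\Psi$ be the sum of the squares of the sizes of the orbits in $\cP$.

A \emph{move} fixes at most $2t$ elements and possibly coarsens $\cP$, in such a way that $\Psi$ decreases by at least $b^2$. Make moves for as long as possible. There are at most $n^{2\gamma}$ of them.

Now call an orbit $\Omega\subseteq\cP$ \emph{large} if $|\Omega|>4b$. There are at most $n^\gamma$ large orbits. For each large orbit $\Omega$ and each tuple $a$ of length at most $t$, the following hold.
\begin{enumerate}
\item Some orbit $\Omega_a$ over $a$ contains all but at most $b$ elements of $\Omega$. Otherwise fixing $a$ is a move.
\item The coherent configuration on $\Omega_a$ is primitive. Otherwise the components of some color form a nontrivial partition of $\Omega_a$ that is invariant over $a$. If it has fewer than $t$ parts, fix $a$ and one element of each part. If it has at least $t$ parts, fix $a$ and merge each part into a single block. The new blocks have equal size, which is at most $|Z|/t\le b$. Either way we have a move.
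\item No other orbit in $\cP$ over $a$ has a map onto $\Omega_a$ that is invariant over $a$. Otherwise fix $a$ and merge each element with its image. The new blocks have size at most $|Z|/3b\le b$, so this is a move.
\end{enumerate}
Apply Proposition~\ref{prop:transfer} to obtain $\cD$, and write $\cA=\cA(\cD)$. We postpone fixing $\cD$.

We claim that, for every large orbit $\Omega$, some $\Omega_a$ has rank greater than $2$. Suppose not. We first show by induction that $\Omega\sm a$ is an orbit over $a$ whenever $a$ has length at most $t/2$ and is an initial segment of a tuple from $\cA$ that begins with $\cD$.

Given this statement for $a$, repeated use of the rank assumption shows that
\begin{equation}\label{eq:symmetric}
\parbox{0.8\textwidth}{for each $j\le t/2$, all $j$-tuples of distinct elements of $\Omega\sm a$ are equivalent over $a$.}
\end{equation}
Let $z$ be the next entry. If $z\in\Omega$, the induction step follows from \eqref{eq:symmetric}. Otherwise suppose $z$ cuts $\Omega\sm a$, and consider a smallest part. As $z$ ranges over its orbit over $a$, we get a family of at most $|Z|$ corresponding parts.

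By \eqref{eq:symmetric}, this family is a $4$-design if the parts have size at least $4$. If they have size $2$ or $3$, it contains all subsets of that size. Both alternatives are impossible, since $\binom{3b}2>|Z|$. So the parts are singletons, and the orbit of $z$ maps invariantly onto $\Omega\sm a$.

If $z\in\cP$, this contradicts (3). If $z\in\bigcup\cD$, then its block is an entry of $a$. Its orbit then has size at most $b$, which is too small. This completes the induction.

For each vertex $w$, choose a short tuple $a_w$ from $\cA$ that determines $w$ over $\cD$. By averaging, there are distinct $p,p'\in\Omega\sm\cD$ such that almost every $a_w$ avoids both. Let $\tau$ be the transposition of $p$ and $p'$. By \eqref{eq:symmetric}, every short tuple from $\cA$ is equivalent over $\cD$ to its image under $\tau$.

Define $gw$ to be the unique vertex such that $(w,a_w)$ is equivalent to $(gw,\tau a_w)$ over $\cD$. Considering the tuple $(a_w,a_x)$ shows that $\chi(gw,gx)=\chi(w,x)$. So $g$ is an automorphism of $\X$, and it fixes almost all vertices. By Lemma~\ref{lem:motion} it is trivial.

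However, if the vertex $w$ represents $p$, then considering $(a_w,p)$ shows that $(w,p)\equiv(gw,p')$. Since $w$ determines $p$, we have $gw\ne w$. This contradiction proves the claim.

For each large orbit choose a tuple $a$ as in the claim, so that $\Omega_a$ carries a PCC of rank at least $3$. Fix $\cD$ and all these tuples. If the minimum of $D$ in $\Omega_a$ exceeds $n^{-\gamma}$, fix a resolving set of size $O(n^\gamma\log n)$. Every element of $\Omega_a$ is then determined.

Otherwise $\Omega_a$ is $\gamma$-sparse. By Lemma~\ref{lem:basic}(1) and (6), it is resolved by the union of $O(\log n)$ neighborhoods, each of size $O(n^{-\gamma}|\Omega_a|)=O(b)$. Fix their centers. By Lemma~\ref{lem:halving}, each element of $\Omega_a$ is determined by at most $\log_2n$ elements of these neighborhoods.

All other elements of $\cA$ have orbits of size at most $4b$. Hence the union $Z'$ of the orbits in $\cA$ of size $O(b)$ spans. Apply Proposition~\ref{prop:transfer} once more, to the partition of $Z'$ into orbits. The names of these orbits are determined by the empty tuple, so they can be omitted. We are left with a spanning set of size $O(n^{\gamma/4}b)\le n^{-\gamma/2}|Z|$.
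\end{proof}

We can now prove Theorem~\ref{thm:main}, which we restate.

\begin{theorem*}
Let $\eps>0$, and let $\X$ be a PCC of degree $n\ge n_0(\eps)$. Then $\X$ is a Cameron sandwich or $\X$ is $\lfloor n^\eps\rfloor$-split. In both cases its WL dimension is at most $n^\eps$.
\end{theorem*}

\begin{proof}
Assume $\eps<1$, let $\gamma=\eps/4$, and suppose there is a sequence of counterexamples with $n\to\infty$. The case of rank $2$ is trivial. If $\X$ has larger rank and is not $\gamma$-sparse, it has a resolving set of size $O(n^\gamma\log n)$. So we may assume $\X$ is $\gamma$-sparse. By Proposition~\ref{prop:linear}, we may also assume it has no linear color.

Start with $\lfloor n^\eps\rfloor$-equivalence and the spanning set $Z=V$. After at most $2/\gamma$ applications of Proposition~\ref{prop:descent}, we have a spanning set of size less than $n^{3\gamma}$. Fix all its elements. We have used $O(n^{3\gamma})$ operations in total, so the depth was sufficient throughout, and every vertex is now determined.

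Replace each fixed element by a vertex representing it. This gives a tuple of $O(n^{3\gamma})$ vertices that determines every vertex under $\lfloor n^\eps\rfloor$-equivalence. Thus $\X$ is $\lfloor n^\eps\rfloor$-split, a contradiction.
\end{proof}

\end{document}
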